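\documentclass{amsart}
\usepackage{amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}
\def\A{\mathbf A}\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\C{\mathbf C}\def\F{\mathbf F}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cU{\mathcal U}\def\cP{\mathcal P}
\def\m{\mathfrak m}\def\p{\mathfrak p}\def\q{\mathfrak q}\def\pgl{\mathfrak{pgl}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\SU{\mathrm{SU}}
\def\PSL{\mathrm{PSL}}\def\PGL{\mathrm{PGL}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Symmetric power functoriality for $\GL_n$]{Symmetric power functoriality for polarizable automorphic representations of $\GL_n$}
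\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n$ over a CM field, with full monodromy. If $n\ge5$, assume that its exterior powers have regular weight. We show that $\Sym^m\pi$ is automorphic and cuspidal for every $m\ge1$, whether or not its weight is regular.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\pi$ be a cuspidal automorphic representation of $\GL_n(\A_F)$, where $F$ is a number field, and let $\xi$ be an algebraic representation of $\GL_n$. We say that $\xi(\pi)$ exists if there is an isobaric automorphic representation whose Langlands parameter at every place $v$ is $\xi\circ\operatorname{rec}(\pi_v)$. Langlands conjectured that it always does.

For $n=2$ and $\xi=\Sym^m$, the cases $m\le4$ are due to Gelbart--Jacquet, Kim--Shahidi and Kim \cite{GJ,KS,Kim}. Newton and Thorne treated all $m$ for regular algebraic $\pi$ without CM, first over $\Q$ \cite{NT1,NT2} and then over totally real fields \cite{NT3}. We extend their theorem to higher rank. The substitute for the non-CM condition is \emph{full monodromy}: the Zariski closure of the image of the Galois representation $r_{\pi,\iota}$ contains $\SL_n$.

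\begin{introthm}\label{A}
Let $F$ be a CM field, and let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n(\A_F)$ with full monodromy. If $n\ge5$, suppose that the exterior powers of $r_{\pi,\iota}$ have distinct Hodge--Tate weights at each embedding. Then $\Sym^m\pi$ exists and is cuspidal for every $m\ge1$. The same is true of $\xi(\pi)$ for every irreducible algebraic representation $\xi$ of $\GL_n$.
\end{introthm}

The case $n=2$ gives back the main theorem of \cite{NT2}, by quadratic base change and descent. For $n\ge5$ the condition on the weight excludes finitely many hyperplanes, and does not depend on $m$. We do not know how to remove it, and we do not treat representations which are not polarizable.

\begin{introcor}
For $\pi$ as in Theorem \ref{A} and $\xi$ irreducible of dimension greater than $1$, the completed $L$-function $\Lambda(s,\pi,\xi)$ is entire and satisfies the expected functional equation.
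\end{introcor}

The new difficulty when $n\ge3$ is one of weight. The number of Hodge--Tate weights of $\Sym^mr_{\pi,\iota}$ grows like $m^{n-1}$, and they lie in an interval of length $O(m)$. For large $m$ the lifting is therefore not cohomological, and is out of reach of automorphy lifting theorems. We apply such theorems instead to the representations by which one twists in a converse theorem. There are three steps.

The first (\S\S\ref{s2}--\ref{s3}) is to construct tensor products and base changes of these twisting representations. As in \cite{KW,ADP,NT2}, we use congruences, with auxiliary ramification to keep the residual images large. Our lifting theorem is modelled on those of \cite{NT2,NT3}: it rests on the vanishing theorem of \cite{NT4}, and it patches modules of unbounded rank, as Pan does \cite{Pan}. It shows that on a definite unitary group, the projector onto the forms whose transfer exists has bounded denominators as the level grows. We then show that such a projector is trivial. This is in the spirit of Mazur's theorem that the spectrum of the Hecke algebra is connected \cite{Maz}.

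The second step (\S\ref{s4}) is a converse theorem, in the tradition of \cite{CPS}, which uses only twists by generic cusp forms on $\SO_{2N+1}$ with a fixed discrete series at infinity. It shows that tensor products of tempered cuspidal representations over $F$ are automorphic. For $\GL_2\times\GL_2$ and $\GL_2\times\GL_3$ this is contained in \cite{Ram,KS}.

At this point $\xi(\pi)$ is only a difference of automorphic representations. The third step (\S\ref{s5}) shows that the Satake parameters of $\pi$ obey the Sato--Tate law, which forces this difference to be a single cuspidal representation. It begins with an argument of Helson \cite{Hel} on measures with integral Fourier coefficients.

\textbf{Notation.} CM fields are totally imaginary, and $F^+$ is the maximal totally real subfield of $F$. We follow \cite{BLGGT} for the terms polarized, automorphic and potentially diagonalizable, and for the relation $\sim$. RACSDC means regular algebraic, conjugate self-dual and cuspidal. We write $\iota$ for an isomorphism $\overline\Q_p\to\C$, and $\cO$ for the integers of a large finite extension of $\Q_p$, with uniformizer $\varpi$.

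We use the following without comment: local-global compatibility and temperedness for RACSDC representations \cite{Car}; their conjugation by $\operatorname{Aut}(\C)$ \cite{Clo}; soluble base change and descent \cite{AC}, \cite[Lemma 2.2.2]{BLGGT}; the existence of soluble CM extensions and of characters with prescribed local behaviour \cite[\S4.1]{CHT}; transfer to and from definite unitary groups \cite{Lab}; and Rankin--Selberg theory. We also use these two facts.

\begin{itemize}
\item[(L)] \cite[Theorems 4.2.1, 4.4.1]{BLGGT}. Let $r:G_F\to\GL_n(\overline\Q_p)$ be automorphic and potentially diagonalizable, with $p>2(n+1)$, $\zeta_p\notin F$, and $\overline r|_{G_{F(\zeta_p)}}$ irreducible. Every regular, polarized, potentially diagonalizable lift of $\overline r$ with finite ramification is automorphic. Suppose given local lifts, regular and potentially diagonalizable above $p$, at a finite set of split places containing the $p$-adic and ramified ones. Then there is an automorphic lift with the same multiplier, unramified elsewhere, which is related to them by $\sim$.
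\item[(M)] Full monodromy is independent of $\iota$ \cite[Theorem 3.19, Remark 3.22]{Hui}. It implies that the projective residual image lies between $\PSL_n(\F_p)$ and $\PGL_n(\F_p)$ for all $p$ split in a suitable number field, outside a set of density zero (\cite{Lar}; see \cite[\S\S5.2--5.3]{BLGGT}). Conversely, full monodromy holds if $\operatorname{ad}^0\overline r_{\pi,\iota}$ is irreducible, since the projective monodromy group has non-zero Lie algebra.
\end{itemize}

\section{An automorphy lifting theorem for tensor products}\label{s2}

In this section and the next, $n\ge3$ is unrelated to Theorem \ref{A}. Fix CM fields $F_0\subset F$ and a RACSDC representation $\theta$ of $\GL_{n'}(\A_F)$, with $n'<n$. Call a RACSDC representation $\sigma$ of $\GL_n(\A_{F_0})$ \emph{good} if $r_{\sigma,\iota}|_{G_F}\otimes r_{\theta,\iota}$ is automorphic. This is independent of $\iota$, and is preserved by automorphisms of $\C$ which fix $\theta$. In this section we assume:
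\begin{itemize}
\item[($*$)] Either $\theta$ is the trivial character, or $F=F_0$ and $\theta$ is a twist of the Steinberg representation at two places of different residue characteristics.
\end{itemize}
A connected semisimple subgroup of $\GL_d$ containing a regular unipotent element is a principal $A_1$, $\mathrm{Sp}_d$, $\SO_d$ ($d$ odd), $G_2$ or $\SL_d$ \cite[11.6]{Kat}. Each is irreducible, has weights of multiplicity one, and is its own normalizer up to scalars. Suppose that $\sigma$ has full monodromy. By Goursat's lemma the derived monodromy group of $(\sigma,\theta)$ is then a product. Hence the tensor product has enormous image on $G_{F(\zeta_{p^\infty})}$, in the sense of \cite{NT4}. Call $g\in G_{F_0(\zeta_{p^\infty})}$ \emph{regular for $\sigma$} if $g^{[F:F_0]!}$ acts on the tensor product with distinct eigenvalues. These elements form a dense open set.

For semisimple $h\in\GL_n(\overline\F_p)$, let $\mathfrak z(h)$ be the space of trace zero matrices which are scalar on each eigenspace of $h$. Call $h$ admissible if $p>n$ or its eigenvalues are distinct. Call $\overline\rho:G_{F_0}\to\GL_n(\overline\F_p)$ \emph{ample} if $H=\overline\rho(G_{F_0(\zeta_{p^\infty})})$ is irreducible, $H^0(H,\pgl_n)=H^1(H,\pgl_n)=0$, and every non-zero submodule of $\pgl_n$ pairs non-trivially with $\mathfrak z(h)$ for some admissible $h\in H$. If $p\ge2(n+1)$, it suffices that $\overline\rho|_{G_{F_0(\zeta_p)}}$ be irreducible \cite[Appendix]{Tho}.

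\begin{theorem}\label{lift}
Let $p$ be any prime. Let $\sigma_0,\sigma_1$ be RACSDC representations of $\GL_n(\A_{F_0})$ of the same weight, with trivial central character and full monodromy, and potentially unramified everywhere. Put $\rho_i=r_{\sigma_i,\iota}$. Suppose that $\overline\rho_0=\overline\rho_1$ is ample, and that $\rho_0\sim\rho_1$ on an open subgroup of each decomposition group above $p$. If $\sigma_0$ is good, then so is $\sigma_1$.
\end{theorem}

Put $N=nn'$. Let $r_i$ be the twist of $\rho_i|_{G_F}\otimes r_{\theta,\iota}$ by a character, independent of $i$, which makes $r_i^c\cong r_i^\vee\epsilon^{1-N}$. After a soluble base change preserving $H$, we may assume the following. The extension $F/F^+$ is unramified at the finite places, and $F^+\ne\Q$. The places above $p$ split in $F_0/F_0^+$. The $\rho_i$ are unramified outside $p$, and are crystalline with $\rho_0\sim\rho_1$ above $p$. The $r_i$ are semistable everywhere, and ramified only at split places.

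\begin{lemma}\label{family}
After a further such base change, there are a complete Noetherian local $\cO$-domain $B$, points $x_0,x_1:B\to\cO$, and for each $k\ge1$ a set $Q_k$ of split places and a polarized representation $\rho^{(k)}:G_{F_0}\to\GL_n(B/\m_B^k)$, with the following properties.
\begin{enumerate}
\item $\rho^{(k)}$ is unramified outside $p$ and $Q_k$, and $x_i\circ\rho^{(k)}=\rho_i\bmod\varpi^k$.
\item Above $p$, it is a subquotient of a lattice in a crystalline representation, with Hodge--Tate weights in a fixed interval.
\item $|Q_k|$ is constant and $q_v\equiv1\bmod p^k$ for $v\in Q_k$. The Frobenius elements at $Q_k$ converge to elements regular for $\sigma_0$ and $\sigma_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the $\rho_i$ to homomorphisms $G_{F_0^+}\to\mathcal G_n(\cO)$ with the same reduction, where $\mathcal G_n$ is the group of \cite{CHT}. After conjugation by a scalar they agree modulo $\SL_n$. We consider only lifts which agree with them modulo $\SL_n$.

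We first join $\rho_0$ to $\rho_1$ by a geometrically irreducible local family at each $v\mid p\infty$. For $v\mid p$, take the component of the crystalline lifting ring which contains both. Its determinant varies by an unramified character, so over a finite cover we can twist to make it constant. This changes the $\rho_i$ by unramified characters of order dividing $n$, which a base change removes. For $v\mid\infty$, use the completion of the hypersurface of symmetric matrices of given determinant. It is normal, because its generic fibre is smooth and its special fibre is generically smooth. Let $B$ be the reduced completed tensor product of these rings and of $\cO\llbracket X\rrbracket$, with $x_i(X)=i\varpi$.

Let $v$ be a split place with $q_v\equiv1\bmod p^k$ at which the residual Frobenius $h$ is admissible. Allow the lifts which decompose along the eigenspaces of $h$, with inertia acting by a scalar on each summand. This condition is formally smooth modulo $\m^k$. Its dual consists of the unramified classes in $H^1(F_{0,v},\pgl_n(1))$ whose value on Frobenius is orthogonal to $\mathfrak z(h)$.

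By ampleness and inflation-restriction, a non-zero class in $H^1(F_0^+,\pgl_n(1))$ remains non-zero on $\ker\overline\rho_0\cap G_{F_0(\zeta_{p^\infty})}$. Its values there span a submodule. So some $g\in G_{F_0(\zeta_{p^\infty})}$ with admissible image violates the dual condition. After a small perturbation, $g$ is regular for both $\sigma_i$. Finitely many such $g$ account for all the classes unramified outside $p\infty$. Choose $Q_k$ by approximating them with Frobenius elements.

Now no non-zero class unramified outside $p\infty Q_k$ satisfies the dual conditions at $Q_k$. By Poitou--Tate duality, obstructions in $H^2(\mathfrak{sl}_n)$ are detected locally. Moreover, global classes in $H^1(\mathfrak{sl}_n)$ can be prescribed at $p\infty$, and at $Q_k$ modulo the local conditions. Start from the pair $(\rho_0,\rho_1)$, which is defined over the image of $B/\m_B^k$ in $(\cO/\varpi^k)^2$. We can lift it through successive small extensions to $B/\m_B^k$, keeping it conjugate to the local families at $p\infty$. Property (2) follows since the local rings are reduced, with a dense set of crystalline points.
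\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Form $r^{(k)}$ from $\rho^{(k)}$ as we formed $r_i$ from $\rho_i$, and replace $Q_k$ by the set of places of $F^+$ above it. We pass freely to subsequences in $k$. At each place of $Q_k$, the images of Frobenius and of a tame generator converge to commuting matrices over $B$. Replace $B$ by a finite extension which contains their eigenvalues, and lift the $x_i$.

Fix a large finite set $S$ of split places. Let $P_k$ classify the following data. The first is a conjugate self-dual deformation $D$ of the group determinant of $\overline r_0$, unramified outside $S\cup Q_k$ and semistable with weights in a fixed interval, as in \cite[\S2]{NT4}. The second is a choice, for $v\in Q_k$, of characters $\chi_{v,1},\dots,\chi_{v,N}$ lifting the given residual eigenvalues, with sum $D|_{W_{F_v}}$ and of order dividing $p^k$ on inertia. Then $P_k$ maps to $B/\m_B^j$ for $k\gg j$. It has a bounded number of generators \cite[\S2]{NT4}. The inertial characters make it an algebra over $\Lambda=\cO\llbracket y_1,\dots,y_d\rrbracket$, where $d=N|Q_k|$.

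Choose surjections $A=\Lambda\llbracket z_1,\dots,z_g\rrbracket\to P_k$. Their kernels converge to an ideal $I$, and we obtain a map $A/I\to B$. Let $\p_i\subset A$ be the kernel of the composite with $x_i$. It contains $y_1,\dots,y_d$.

We claim that the $y_j$ generate the maximal ideal of $(A/I)_{\p_0}$. Take an integral tangent vector which kills them. Modulo $\varpi^j$ it gives a first order deformation $D$ of level $Q_k$ whose characters $\chi_{v,i}$ are unramified. In the rest of this paragraph we may multiply it by powers of $p$ which are independent of $j$ and $k$. By \cite[\S2]{NT4}, $D$ then comes from a representation $(1+\varepsilon\phi)r_0$. On inertia at $v\in Q_k$, the cocycle $\phi$ commutes with $r_0(\mathrm{Frob}_v)$ and is orthogonal to its powers under the trace. The discriminant of $r_0(\mathrm{Frob}_v)$ has bounded valuation, so $\phi$ becomes unramified at $Q_k$. By \cite[Theorem A]{NT4}, the pseudodeformation ring of level $S$ has finite cotangent module at $r_0$ (see \cite[\S2]{NT2}). So $D$ becomes constant, and so do its simple Frobenius eigenvalues. Letting $j\to\infty$ proves the claim.

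Let $M_k$ be the module of algebraic modular forms on the definite unitary group of rank $N$, in the weight of $r_0$, localized at the residual data. The level at $S$ is fixed and sufficiently small, and is Iwahori above $p$. The level at $v\in Q_k$ is the kernel of $\mathrm{Iw}_v\to(\Z/p^k)^N$. As in \cite[\S4]{NT4} and \cite[\S2]{NT2}, $M_k$ is a $P_k$-module, free over $\cO[(\Z/p^k)^d]$, and its coinvariants are the forms of Iwahori level at $Q_k$.

For $k\gg j$, the Iwahori--Hecke algebra at $v$ is $(\cO/\varpi^j)[t_1^{\pm1},\dots,t_N^{\pm1}]\rtimes S_N$ modulo $\varpi^j$, and $t_a$ acts as $\chi_{v,a}(\mathrm{Frob}_v)$. Given eigenvalues $\alpha_a$, put $E=\prod_{a\ne b}(t_a-\alpha_b)$, $\delta=\prod_{a\ne b}(\alpha_a-\alpha_b)$ and $\mathrm{Tr}=\sum_{s\in S_N}s$. If $f$ is a spherical eigenvector with parameter $\alpha$, then $Ef$ is an $\alpha$-eigenvector for the $t_a$, and $\mathrm{Tr}\,Ef=\delta f$. If $f$ is an $\alpha$-eigenvector for the $t_a$, then $E\,\mathrm{Tr}f=\delta f$. So at $x_0$ and $x_1$ we can move eigenvectors between spherical and Iwahori level, with bounded loss in their order.

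Fix a non-principal ultrafilter on the indices $k$, and let $M$ be the inverse limit over $j$ of the ultraproducts of the modules $M_k\otimes_\Lambda A/\m_A^j$. Through the second factor, $M$ is the completion of a free $A$-module, so it is flat. Let $C$ be the Koszul complex, in degrees $0,\dots,g$, of the operators $z_a\otimes1-1\otimes z_a$ on $M$. Every $a\in I$ is a limit of elements $a_k$ which kill $M_k$. Since $a_k\otimes1-1\otimes a_k$ lies in the ideal generated by these operators, $a$ is homotopic to zero on $C$. As $r_0$ is automorphic, $H^0(C\otimes A/\p_0)\ne0$. This module is torsion-free, so $C_{\p_0}$ is not exact.

If $a_1,\dots,a_h\in I$ is a regular sequence in $A_{\p_0}$, the long exact sequences give surjections
\[H^{i-h}(C_{\p_0}/(a_1,\dots,a_h))\to H^i(C_{\p_0}).\]
Hence $I_{\p_0}$ has height at most $g$. By the claim, $(A/I)_{\p_0}$ is therefore regular of dimension $d$. Thus $I_{\p_0}=\q_{\p_0}$ for a prime $\q$, and this ideal is generated by a regular sequence of length $g$. The same surjections show that $H^0(C\otimes A/\q)\ne0$. Since $B$ is a domain, $\q\subset\ker(A\to B)\subset\p_1$.

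Take a non-zero element of $H^0(C\otimes A/\q)$, and let $J\subset A/\q$ be the ideal generated by its coordinates in a topological basis of $M$. There is a non-zero $A$-linear map $J\to A/\p_1$. Applying it gives a non-zero element of $H^0(C\otimes A/\p_1)$. So for every $j$ there is an eigenvector of order $\varpi^j$ with the Hecke eigenvalues of $r_1$, first of Iwahori level at some $Q_k$, and then of the fixed level $S$. It follows that $r_1$ is automorphic.
\end{proof}

\section{Connecting automorphic representations}\label{s3}

This section is devoted to the following theorem.

\begin{theorem}\label{regular}
Let $\sigma$ and $\theta$ be as at the start of \S\ref{s2}, without the assumption $(*)$. Suppose that either $\theta$ is trivial, or $F=F_0$ and some local parameter of $\theta$ is irreducible on inertia. Suppose that at some place of $F$ where $\theta$ is unramified, the parameter of $\sigma$ is irreducible on inertia. If $r_{\sigma,\iota}|_{G_F}\otimes r_{\theta,\iota}$ is Hodge--Tate regular, then $\sigma$ is good.
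\end{theorem}

We begin with some reductions. Each uses (L) at a large prime $t$, once to choose new lifts, and once more for the tensor product, to see that goodness is unchanged. The local lifts at $t$ are Fontaine--Laffaille, or restrictions of such, or sums of crystalline characters. All new weights $\lambda$ satisfy $\sum_i\lambda_{\tau,i}=0$ and keep the tensor product regular.

For large $t$, the hypotheses on inertia make the residual tensor product irreducible on $G_{F(\zeta_t)}$. Make a soluble base change which trivializes the residual representations and $\overline\epsilon$ at the relevant places. We can then replace $\theta$ by a lift satisfying $(*)$. We can also replace $\sigma$ by a lift which is Steinberg at some place and whose weight is not self-dual. It has full monodromy, by the list in \S\ref{s2}. Its central character has finite order, and so equals $\alpha/\alpha^c$ with $\alpha$ of finite order. The cyclotomic $\widehat\Z$-extension of $F_0$ has cohomological dimension one, so $\alpha$ is an $n$th power over a finite layer. After a base change and a twist, the central character is trivial.

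Let $\sigma'$ be the automorphic induction of a character from a cyclic CM extension of degree $n$, chosen to satisfy the hypotheses on $\sigma$ in the theorem. It is good, because its tensor product with $\theta$ is again an automorphic induction. Apply the same reduction to $\sigma'$. Here and below we choose $t$ so that $\overline r_\theta$ is irreducible on $G_{F(\zeta_t)}$, which excludes a set of density zero \cite[Proposition 5.3.2]{BLGGT}.

Next choose primes $t$ as in (M) for $\sigma$ and for $\sigma'$. The residual tensor products are irreducible, since $\PSL_n(\F_t)$ is not a subquotient of $\GL_{n'}(\overline\F_t)$. After a last base change, $F_0/F_0^+$ is unramified at the finite places, and we can take $\sigma,\sigma'$ to be everywhere unramified and of the same weight $\lambda$. We choose the $\lambda_\tau$, for $\tau:F_0\to\C$, to be pairwise distinct. Here and below, the central character of a new lift is unramified of $t$-power order, and we remove it by twisting.

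We now add two supercuspidal places, following the idea of \cite{KW}. Let $\mathsf H\supset F$ be a Galois number field. Let $t\equiv1\bmod2n^2$ be large, split in $\mathsf H$, and as in (M) for both representations. There is $g\in G_{\mathsf H}$ such that $\overline\epsilon(g)$ has order $n$ and both projective images of $g$ are conjugate to $\operatorname{diag}(1,\zeta_n,\dots,\zeta_n^{n-1})$. Indeed, take an $n$th power with the right cyclotomic value and adjust it by the commutator subgroup. The image of that subgroup in $\PSL_n(\F_t)^2$ is everything or the graph of an automorphism, and automorphisms preserve the class in question.

So there are a prime $q$ split in $\mathsf H$, of order $n$ modulo $t$, and a place $v\mid q$ at which both residual representations are induced from the unramified extension of degree $n$. Multiply the inducing characters by a tame character of order $t$, and apply (L). Then $\sigma,\sigma'$ have the same depth zero supercuspidal type at $v$. A local Galois representation of this type is irreducible modulo every prime other than $t$ and $q$.

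Do this once, obtaining $(t_2,q_2,v_2)$. Let $h$ be the length of an interval containing all the Hodge--Tate weights of $\sigma$. Let $\cP$ consist of $t_2$, $q_2$, the primes ramified in $F_0$, and the primes up to $n(h+3)$. Do it again, obtaining $(t_1,q_1,v_1)$ with $t_1,q_1\notin\cP$. This time let $\mathsf H$ contain $\zeta_n$, $q_2^{1/n}$, and the finitely many extensions of $F_0$ of degree at most $n$ which are unramified outside $\cP$.

Finally we add a place which will tend to infinity. By \cite[Theorem 7.3.2]{LLLM}, there is a non-zero $P\in\Z[X_1,\dots,X_n]$ with the following property. Let $\tau=\bigoplus\omega^{\mu_i}$ be a tame type for $\Q_l$, with $\mu$ decreasing, $\mu_1-\mu_n<l-1$ and $P(\mu)\not\equiv0\bmod l$. Then the potentially crystalline lifting ring of a semisimple residual representation, of type $\tau$ and of any of the weights in $\lambda$, is zero or a domain. Here the coefficient ring is large and unramified. We may take $P$ symmetric. Twisting translates $\mu$ along $(1,\dots,1)$, so for large $l$ we may also take $P$ invariant under these translations.

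Let $t$ be squarefree, with all prime factors large and with $\varphi(t)/t$ small. Let $t_0$ be one of the factors. Of the $t^{n-1}$ vectors $b\in\{0,\dots,t-1\}^n$ with sum $0$ modulo $t$, only $O(t^{n-2})$ satisfy $P(-b/t)=0$. So there is one such that no unit multiple of it modulo $t$ satisfies this equation, and such that
\begin{equation}\label{sidon}
b_i+b_j\equiv b_k+b_m\bmod t_0\quad\text{only if}\quad\{i,j\}=\{k,m\}.
\end{equation}
Fix a Galois number field $E\supset F(\zeta_{ntt_1t_2},q_2^{1/n})$ over which $\theta$, the weight and the types are defined. Let $l$ be a large prime split in $E$, and $w$ a place of $F_0^+$ above it. Let $\chi=(\chi_0^{b_1},\dots,\chi_0^{b_n})$, where $\chi_0$ is a character of $\F_l^\times$ of order $t$. In any $l$-adic embedding its exponents are $(l-1)b'_i/t$ for a unit multiple $b'$ of $b$, so the result just quoted applies.

\begin{lemma}\label{ample}
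Let $\sigma_0$ be RACSDC of weight $\lambda$, with the chosen types at $v_1,v_2$, and unramified away from $v_1,v_2,w$. Suppose that its type at $w$ is a product of primary parts of $\chi$. Then $\overline r_{\sigma_0,\iota}$ is ample for $p\notin\cP$. If the $t_0$-part is included, it is ample for all $p$, and $\sigma_0$ has full monodromy.
\end{lemma}

\begin{proof}
One of $v_1,v_2$ shows that $\overline\rho=\overline r_{\sigma_0,\iota}$ is irreducible. Let $p\notin\cP$. If $\overline\rho$ is reducible on $G_{F_0(\zeta_p)}$, then $\overline\rho\cong\overline\rho\otimes\eta$, where $\eta\ne1$ is a power of $\overline\epsilon$ of order dividing $n$. If $p\in\{t_1,q_1,l\}$, then $q_2$ is an $n$th power modulo $p$. So $\eta$ is trivial at $v_2$ and $\overline\rho$ is reducible there, which is false. For the other $p$, Fontaine--Laffaille theory shows that the tame characters of $\overline\rho$ have digits in an interval of length $h$. Since $p-1>nh$, no two of them differ by $\eta$.

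Now let $p\in\cP$, and let $\Gamma$ be the image of $\overline\rho$. It is primitive. Indeed, a field from which $\overline\rho$ were induced would be unramified outside $p$, so $v_1$ would split in it. By \cite[Theorem 0.2]{LP}, $\Gamma$ therefore has a normal subgroup $\Gamma_1$, of index bounded in terms of $n$, which is a central product of scalars and quasi-simple groups of Lie type in characteristic $p$. As $t_0$ is large, $\Gamma_1$ contains the element of inertia at $w$ with eigenvalues $\zeta_{t_0}^{b_i}$. By \eqref{sidon}, $\Gamma_1$ is irreducible and has a single quasi-simple factor. This factor is defined over a large field. By Steinberg's theorems its representation extends to the algebraic group, and by \eqref{sidon} again we may take the highest weight $\mu$ to be restricted.

The weights satisfy no non-trivial relation $\mu_1+\mu_2=\mu_3+\mu_4$. This has three consequences. The representation is not self-dual, so the type is $A$, $D$ or $E_6$. We have $\langle\mu,\alpha^\vee\rangle\le1$ for simple roots $\alpha$. And $\mu$ is orthogonal to each simple root $\alpha$ orthogonal to the highest root $\beta$, because $\mu+s_\alpha s_\beta\mu=s_\alpha\mu+s_\beta\mu$. Only the standard representation of $\SL_n$ and its dual remain.

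So $\Gamma$ has a normal subgroup $\SL_n(\F_q)$ or $\SU_n(\F_q)$ with $q$ large. Being perfect, it lies in $H$. Its $H^0$ and $H^1$ in $\pgl_n$ are those of the algebraic group \cite{CPSK,Avr}, and these vanish because $\pgl_n$ is an induced module. Every non-zero submodule contains the image of $\mathfrak{sl}_n$, which pairs non-trivially with a Cartan subalgebra since $n\ge3$. Thus $\overline\rho$ is ample. Taking $p\nmid n$ and using (M) gives full monodromy.
\end{proof}

Let $U$ be the unitary group of the standard hermitian form on $F_0^n$, and $G$ its adjoint group. Put $\Gamma=G(F_0^+)$. Let $G^+\subset G(\A^\infty)$ be the open subgroup generated by $\Gamma$ and $U(\A^\infty)$. By the Hasse norm theorem, $\Gamma\backslash G^+$ is the quotient of $U(F_0^+)\backslash U(\A^\infty)$ by the centre. Let $K\subset G(\widehat\cO_{F_0^+})$ be the principal congruence subgroup of level $v_1v_2$. Then $\Gamma$ acts freely on $G^+/K$. Let $K_w\subset K$ be the subgroup which is Iwahori at $w$, let $V$ be the algebraic representation attached to $\lambda$, and put
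\[M_w=\{f:G^+\to V\mid f(\gamma gk)=\chi(k)^{-1}\gamma f(g)\text{ for }\gamma\in\Gamma,\ k\in K_w\}.\]
Fix representatives $g_i$ for $\Gamma\backslash G^+/K$, trivial at almost all places. A point $x$ of $X=\Gamma\backslash G^+/K_w$ consists of an index $i$ and a flag in $\F_l^n$. Choose a representative $g_x\in g_iG(\cO_w)$. Then $M_w=V^X$, and an endomorphism of $M_w$ is a matrix with entries in $\operatorname{End}(V)$.

Let $\varepsilon$ be the idempotent of the types at $v_1,v_2$. The eigenforms in $\varepsilon M_w$ correspond to RACSDC representations as in Lemma \ref{ample}. Let $e_w$ and $e'_w=\varepsilon-e_w$ be the projectors onto those which are good and those which are not.

\begin{lemma}\label{denom}
The entries of $e_w$ and $e'_w$ lie in a finite set independent of $w$. Each row and column has a bounded number of non-zero entries.
\end{lemma}

\begin{proof}
These operators are defined over $E$, and are orthogonal projectors in every complex embedding. A $K$-stable adelic lattice in $V$ gives lattices $\Lambda_i\subset V$, and a lattice $\bigoplus_x\Lambda_{i(x)}\subset M_w$. So it is enough to bound the denominator of $e_w$ on this lattice independently of $w$. The denominator of $\varepsilon$ is bounded.

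Fix a $p$-adic place of $E$. Let $\mathbf T$ be a local factor of the integral unramified Hecke algebra of $\varepsilon M_w$, after an unramified extension of coefficients. It is reduced, and carries a Galois representation because the residual representation is irreducible. So it receives a map from the completed tensor product $R$ of the potentially crystalline lifting rings at the places of $F_0^+$ above $p$. The ring $R[1/p]$ is regular. If two points of $\mathbf T$ lie on the same connected component, then one is related by $\sim$ to a Galois conjugate of the other. By Theorem \ref{lift}, $e_w$ is therefore the image of an idempotent of $R[1/p]$.

If $p\notin\cP\cup\{q_1,l\}$, then $R$ is formally smooth, and $e_w\in\mathbf T$. The same conclusion holds for $p=l$. To see this, choose lattices in the local representations at $w$ which have semisimple reduction. They give points of a domain, by the choice of $\chi$. Moreover, two lattices in one representation are related by $\sim$ over a finite extension, by the proof of \cite[Lemma 1.4.1]{BLGGT}. So Theorem \ref{lift} applies to any two points of $\mathbf T$, up to Galois conjugation.

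For each of the remaining primes, $R$ is a versal ring of a product of the stacks of \cite[\S4.8]{EG}. This product is flat, $p$-adic, of finite type, and independent of $w$. Take a smooth affine cover. Its ring is excellent with regular generic fibre, so some $p^c$ lies in the conductor of its normalization. Normalization commutes with regular morphisms, and hence $p^ce_w\in\mathbf T$.
\end{proof}

For a split place $u$, let $T_u$ be the Hecke operator of $\operatorname{diag}(\varpi_u,1,\dots,1)$.

\begin{proposition}\label{rigid}
For a sequence of places $w\to\infty$, let $e_w$ be a non-zero endomorphism of $M_w$ satisfying the conclusion of Lemma \ref{denom}. Suppose that it commutes with $T_u$ for $u\ne v_1,v_2,w$. Then there is a non-zero $h\in\mathcal H(G^+,K)$ such that, along a subsequence, $e_w-h$ has $o(|X|)$ non-zero entries.
\end{proposition}

\begin{proof}
Write $e=e_w$, and let $Y\subset X^2$ be its support. We take $u$ large, and then $w$ large in terms of $u$. The notation $o(1)$ refers to this iterated limit, and implied constants are independent of $u$ and $w$. Let $d$ be the degree of $T_u$. Each of its cosets $sK$ gives an edge $x\to x'$, defined by $g_xs=\gamma g_{x'}k$ with $\gamma\in\Gamma$ and $k\in K_w$. This edge contributes $\chi(k)^{-1}\gamma$ to $T_u(x,x')$. The element $\gamma$ depends only on $i(x)$ and $s$.

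\emph{Step 1. Two given vertices are the sources of $O(1)$ pairs of distinct edges with a common target.} The same holds with sources and targets exchanged, by the same proof. Such a pair gives an element $\delta=\gamma_1\gamma_2^{-1}$ which takes one flag to the other. It determines the pair, since two distinct lattices of equal covolume have at most one common sublattice of index $q_u$. The quotients $\delta'\delta^{-1}$ fix a flag modulo $w$, and lie in a finite set independent of $w$. For large $w$ they therefore lie in a Borel subgroup over $\overline\Q$. Since $\Gamma$ has no unipotent elements other than $1$, they commute, and lie in a torus split by an extension of bounded degree. Their root values have absolute value $1$ away from $u$, and bounded valuations above $u$. There are $O(1)$ such numbers.

\emph{Step 2.} Expand $T_ue=eT_u$. Each side has $d|Y|$ non-zero terms. By Step 1, all but $O(|Y|)$ of them are the only term of that side in their matrix entry. So all but $O(|Y|)$ are matched in identities
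\begin{equation}\label{match}
\chi(k)^{-1}\gamma\,e(x',y')=\chi(k')^{-1}e(x,y)\,\gamma',
\end{equation}
attached to edges $x\to x'$ and $y\to y'$.

\emph{Step 3.} Let $G_\infty=G(F_0^+\otimes\mathbf R)$. For each index $i$, the proportion of the $\gamma$ which lie in a given closed null subset of $G_\infty$ is $o(1)$. This follows from the mixing property of Hecke operators \cite{COU}: the norm of $T_u/d$ tends to $0$ on the orthogonal complement of the automorphic characters, uniformly in the level.

For non-zero $a,a'\in\operatorname{End}(V)$, the set $\{g\in G_\infty:ga'\in aG_\infty\}$ is closed and semi-algebraic. Suppose that it is not null. Then it has interior, so the image of $a'$ is stable under $G_\infty$. Hence $a$ and $a'$ are invertible and normalize $G_\infty$. As the $\lambda_\tau$ are distinct, they induce inner automorphisms. So $a=cb$ and $a'=c'b'$, with $c,c'$ scalars and $b,b'\in G_\infty$. The set of $\gamma\in\Gamma$ with $b^{-1}\gamma b'\in\Gamma$ is empty or a coset of $\Gamma\cap b\Gamma b^{-1}$. If it is Zariski dense in $G_\infty$, then conjugation by $b$ is defined over $\Q$, and so $b,b'\in\Gamma$.

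Thus, apart from $o(d|Y|)$ exceptions, the entries in \eqref{match} have the form $cb$ and $c'b'$, where $b,b'$ lie in a fixed finite subset of $\Gamma$ and $\gamma b'=b\gamma'$.

\emph{Step 4.} For the entries $e(x,y)=cb$ of this form, put
\[\kappa(g_xk,\,k^{-1}g_x^{-1}bg_yk')=\chi(k)^{-1}\chi(k')c\qquad(k,k'\in K_w),\]
and extend by zero to a function $\kappa(g,\beta)$ on $(\Gamma\backslash G^+)\times G^+$. The corresponding part of $e$ is $f\mapsto\int\kappa(g,\beta)f(g\beta)\,d\beta$, where $K_w$ has volume $1$. The variable $\beta$ stays in a fixed compact set, and $\kappa(g,\cdot)$ is supported on $O(1)$ cosets of $K_w$. For $\beta_u=1$, the identity \eqref{match} says that $\kappa(gs,\beta)=\kappa(g,\beta)$. Hence, with $T_u$ acting in the variable $g$,
\[\langle T_u\kappa,\kappa\rangle=(1-o(1))\,d\,\|\kappa\|^2.\]
By mixing, $\|\kappa-\kappa^0\|=o(\|\kappa\|)$, where $\kappa^0$ is the projection of $\kappa$ to the span of the characters in $g$.

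The function $\kappa^0(g,\cdot)$ is left invariant under the pro-$l$ Iwahori subgroup at $w$. This group has orbits of size at least $l$ on the non-trivial cosets of $\mathrm{Iw}_w$ in $G(\cO_w)$. By Cauchy--Schwarz, the part of $\kappa$ with $\beta_w\notin\mathrm{Iw}_w$ is negligible. On the rest we may take $\beta_w=1$. The characters which occur are then unramified at $w$, and so lie in a fixed finite group. Each non-trivial one is non-trivial on the cosets of $T_u$ for arbitrarily large $u$, so its contribution is negligible too.

Therefore $\kappa$ is within $o(\|\kappa\|)$ of its mean $h(\beta)$ over $g$, which is $K$-biinvariant away from $w$. Round $h$ to the finite set of values of $\kappa$. The result is non-zero and lies in a fixed finite set, so it is constant along a subsequence. It differs from $e$ in $o(|Y|)$ entries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
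Both $\sigma$ and $\sigma'$ contribute to the analogue of $\varepsilon M_w$ with $\chi$ trivial. Multiplying the character by the $p$-part of $\chi$ does not change this space modulo $p$. Introduce the primary parts one at a time, starting with $t_0$. By Lemma \ref{ample}, Fontaine--Laffaille theory and Theorem \ref{lift}, goodness is unchanged at each step. So $e_w\ne0$. If $\sigma$ is not good, then $e'_w\ne0$ as well.

In that case, let $h,h'$ be given by Proposition \ref{rigid}. A fixed non-zero Hecke operator has $\gg|X|$ non-zero entries, since distinct elements of $\Gamma$ act differently on most flags modulo $w$. Therefore $h$ and $h'$ lie in $\varepsilon\mathcal H(G(\A^\infty),K)\varepsilon$. This is the tensor product of a matrix algebra, coming from $v_1$ and $v_2$, with a spherical Hecke algebra, which is a domain. For $a$ in the matrix algebra we have $e_wae'_w=0$, and so $hah'=0$. This is impossible.
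\end{proof}

\section{A converse theorem}\label{s4}

Let $k$ be a totally real field and $N\ge2$. Let $G=\SO_{2N+1}$ be the split group over $k$. A generic cuspidal representation $\tau$ of $G(\A)$ has a lift to $\GL_{2N}$, compatible with local parameters and $\gamma$-factors \cite{CKPSS,JS}. Fix a finite place $v_0$ and a generic supercuspidal representation $\tau_0$ of $G(k_{v_0})$ with irreducible parameter. For a generic discrete series $\tau_\infty$, let $\mathcal T(\tau_0,\tau_\infty)$ be the set of generic cuspidal $\tau$ with these components. Their lifts are cuspidal, self-dual and regular algebraic, so they are tempered.

\begin{theorem}\label{converse}
Let $\Pi=\bigotimes\Pi_v$ be an irreducible admissible representation of $\GL_N(\A)$ with every $\Pi_v$ tempered. Let the parameter of $\tau_\infty$ be sufficiently far from the walls, in terms of $\Pi$ and $v_0$. Suppose that for all $\tau\in\mathcal T(\tau_0,\tau_\infty)$, the function $\Lambda(s,\Pi\times\tau)$ is entire, bounded in vertical strips, and satisfies its functional equation. Then there is an isobaric sum of unitary cuspidal representations which agrees with $\Pi$ at all finite places $v\ne v_0$.
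\end{theorem}

We first recall the local integrals. Write the quadratic space as $L_0\oplus ke_0\oplus L_\infty$, with $L_0=k^N$ and $L_\infty$ isotropic. Let $H$ and $Q$ be the stabilizers of $e_0$ and $L_0$, and let $M=\GL(L_0)\subset H$. Let $J$ be the unipotent radical of $Q\cap H$, and $J^-$ its opposite. For $y\in L_0$, let $u(y)\in Q$ be the Eichler transformation with $u(y)e_0=e_0+y$. Let $w\in G(k)$ be an involution exchanging $L_0$ and $L_\infty$. The standard maximal unipotent subgroups satisfy $U_G=u(L_0)U_H$, and the generic character $\psi$ of $U_G$ takes $u(y)$ to $\psi(y_N)$.

Let $\ell$ be a $\psi^{-1}$-Whittaker functional on $\Pi_v$. For a Whittaker function $W$ of $\tau_v$ and $f_s\in\Ind_{Q\cap H}^H\Pi_v|\det|^{s-1/2}$, put
\[Z(s,W,f)=\int_{U_H\backslash H}W(h)\,\ell(f_s(h))\,dh.\]
We use the following results of Soudry \cite{Sou}. The integrals are not all zero, and for unramified data they equal $L(s,\Pi_v\times\tau_v)/L(2s,\Pi_v,\wedge^2)$. At a finite place, let $\mathcal Mf(h)=c(s)\int_Jf_s(wjhw)\,dj$. This is a section for $(\Pi_v^\vee,1-s)$. For a suitable rational function $c$ of $q_v^{-s}$, independent of $\tau_v$, we have
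\[Z(1-s,wW,\mathcal Mf)=\gamma(s,\Pi_v\times\tau_v,\psi)\,Z(s,W,f).\]
For tempered data, the usual bounds on Whittaker functions give convergence in $\Re s>0$.

\begin{proof}[Proof of Theorem \ref{converse}]
Let $S=\{v_0\}\cup\{v\mid\infty\}$. Fix a finite set $T$ of places outside $S$, containing two places $v_1,v_2$, and such that $\Pi$, $\psi$ and the quadratic space are unramified outside $S\cup T$. Below, $B$ and $C$ denote exponents which are independent of $\tau_\infty$ and of a large number $A$. We take $\tau_\infty$ so regular that its $K$-finite matrix coefficients are $O(\|g\|^{-A_1})$, with $A_1$ large in terms of $A$ \cite{Mil}.

\emph{Choice of data.} The Whittaker functions of $\tau_S=\tau_0\otimes\tau_\infty$ are integrals of matrix coefficients over $U_G$. So the zeta integrals at $S$ converge for $|\Re s|\le A$. Choose a $K$-finite $W_S$ and flat sections $f_S,f'_S$ such that $Z_S(s)=Z(s,W_S,f_S)$ and $Z'_S(s)=Z(1-s,wW_S,f'_S)$ are non-zero. Let $\Phi_S$ be a matrix coefficient of the same vector, with Whittaker integral $W_S$. Convolve it on the left with a Schwartz function on $u(L_0(k_S))$ whose Fourier transform has compact support and equals $1$ at $\mathbf e=(0,\dots,0,1)$. This does not change its Whittaker integral.

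Choose $\xi\in\Pi^S$, spherical outside $T$, with $\ell(\xi)\ne0$. For $v\notin S$ put $f'_v=\mathcal Mf_v$, where $f_v$ is chosen as follows.
\begin{itemize}
\item Outside $T$, it is $L(2s,\Pi_v,\wedge^2)$ times the spherical section. Then $f'_v$ has the same form.
\item At $v_1$, it is supported on $(Q\cap H)J^-(\varpi^{2j})$, and equals $\xi_{v_1}$ on $J^-(\varpi^{2j})$. Here $j\ge0$ is a parameter. Up to a scalar, this section is a translate of the one for $j=0$ by a central element of $M$.
\item At $v_2$, we take $f'_v$ to be of this form, with $j=0$. Then $f_v(1)$ is a non-zero multiple of $\xi_{v_2}$, because $\mathcal M^{-1}$ is a multiple of an integral of the same shape as $\mathcal M$.
\item At the other places of $T$, it is flat, with $f_v(1)=\xi_v$.
\end{itemize}
Multiply the sections at $T$ by polynomials in $q_v^{-s}$, independent of $j$, so that $f_v$ and $f'_v$ are entire.

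\emph{The basic identity.} Let $\Phi=\Phi_S\Phi^S$ with $\Phi^S\in C_c^\infty(G(\A^S))$, and let $\phi(g)=\sum_{\gamma\in G(k)}\Phi(\gamma g)$. This is a finite sum of cusp forms having the chosen vector at $S$. Let $\mathcal Z(s)$ and $\mathcal Z'(s)$ be the adelic integrals $Z(s,W_\phi,f)$ and $Z(1-s,wW_\phi,f')$. Only the $\tau\in\mathcal T(\tau_0,\tau_\infty)$ contribute to them. The local and global functional equations give
\[Z'_S(s)\,\mathcal Z(s)=\gamma(s,\Pi_S\times\tau_S,\psi)\,Z_S(s)\,\mathcal Z'(s).\]
The left side is holomorphic for $0<\Re s\le A$, and the right side for $1-A\le\Re s<1$. Multiply by $e^{s^2}y_0^s$, where $y_0>0$. The integral of the left side over $\Re s=A$ then equals that of the right side over $\Re s=1-A$.

For a row vector $x\in k^N-\{0\}$, put $\cU_x=\sum\ell\circ\Pi(\delta)$. The sum is over the $\delta\in U_M(k)\backslash M(k)$ with last row $x$. It converges absolutely and has moderate growth \cite[\S6]{CPS}. Unfolding $W_\phi$ gives
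\begin{equation}\label{unfold}
\mathcal Z(s)=\sum_{\gamma\in G(k)/Q(k)}\int_{H(\A)}\sum_{x\ne0}\Big(\int_{\A^N}\Phi(\gamma u(y)h)\psi(-xy)\,dy\Big)\cU_x(f_s(h))\,dh.
\end{equation}
There is a similar expansion of $\mathcal Z'$, with $\Phi(\,\cdot\,w)$ in place of $\Phi$. The terms are indexed by the rational isotropic subspaces $L=\gamma L_0$. We choose $\gamma$ with $\|\gamma\|\ll\hgt(L)^C$, where $\hgt$ is the Pl\"ucker height.

Suppose that $\Phi^S$ is supported in a fixed compact set, and that its level and its supremum are at most $R^C$. On the two lines of integration, the terms indexed by $L$ are then respectively
\begin{equation}\label{bound}
O\big(R^B\hgt(L)^{B-A}\big)\quad\text{and}\quad O\big(R^Bq_{v_1}^{CjA}\hgt(L)^{B-A}\big).
\end{equation}
To see this, put $g=\gamma u(y)h$. Both $y$ and $h$ are bounded polynomially in $\|\gamma\|\|g\|$. The denominators of $x$ are bounded polynomially in $R\|\gamma\|$, and a fixed number of integrations by parts makes the sum over $x$ converge. The dependence on $s$ is through $|\det m|^s$, where $m$ is the Levi part of $h$ in the Iwasawa decomposition. Since $u(y)$ acts trivially on $L_0$, we have $|\det m|^{-1}=\hgt(g^{-1}L)\gg\hgt(L)\|g\|^{-N}$. The powers of $\|g\|$ are absorbed by the decay of $\Phi_S$. The extra factor in the second bound comes from the translation at $v_1$.

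\emph{The main term.} Let $\Omega=\prod_{v\notin S}\cO_v^N$. Consider a box $\mathfrak B=y_1+\mathfrak n\Omega\subset\Omega$, where $\mathfrak n$ is so divisible at $T$ that the principal congruence subgroup $K(\mathfrak n)\cap H$ fixes $f$. Take $\Phi^S$ to be the characteristic function of $u(y_1)K(\mathfrak n)$, divided by the volume of $K(\mathfrak n)\cap H$. After integration in $s$, the term $L=L_0$ of \eqref{unfold} becomes
\[D(\mathfrak B)=\sum_{x\ne0}\widehat{1_{\mathfrak B}}(x)\,\cU_x(\eta(x)\otimes\xi).\]
Here $\eta(x)$, for $x\in k_S^N$, is the integral over $s$, $y_S$ and $h_S$. It is a convergent integral of translates of finitely many vectors of $\Pi_S$, and we apply functionals under the integral sign. It is compactly supported in $x$, and independent of $\mathfrak B$ and $j$. The number $\ell(\eta(\mathbf e))$ is the inverse Mellin transform at $y_0$ of a non-zero function. We choose $y_0$ so that it is non-zero. The formula defines a distribution $D$ on $\Omega$.

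\emph{The support of $D$.} Fix a box $\mathfrak C$, and let $\Sigma$ consist of $T$ and at most one more place outside $S$. Subdivide $\mathfrak C$, at the places of $\Sigma$ only, into boxes of radius $1/R$. Fix a small $\varepsilon>0$. Call such a box \emph{special} if its projection to $k_\Sigma^N$ contains a rational point of height at most $R^\varepsilon$. We claim that
\begin{equation}\label{small}
D(\mathfrak B)=O(R^{-A'})\quad\text{if $\mathfrak B$ is not special,}
\end{equation}
where $A'\to\infty$ as $A\to\infty$. It suffices to prove this for each box $y_1+\mathfrak n\Omega\subset\mathfrak B$ of radius $1/R^2$. Take $q_{v_1}^j\asymp R^\vartheta$, with $\vartheta$ small in terms of $\varepsilon$.

If $L\ne L_0$ contributes to $\mathcal Z$, then it is within $O(q_{v_1}^{-j})$ of $L_0$ at $v_1$. So $\hgt(L)\gg R^\vartheta$, and these terms are acceptable by \eqref{bound}.

If $L$ contributes to $\mathcal Z'$, then $L\cap L_0=0$, by the condition on the support at $v_2$. Moreover $e_0+y_1$ is congruent modulo $\mathfrak n$ to a point of $\pm\gamma e_0+L(\A^S)$. Apply a rational projection onto $L_0$ which kills $L$. We find a rational point of height $O(\hgt(L)^C)$ whose distance from $y_1$ in $k_\Sigma^N$ is $O(\hgt(L)^CR^{-2})$. Since $\mathfrak B$ is not special, $\hgt(L)\gg R^{\varepsilon/C}$. By \eqref{bound} these terms are acceptable if $\vartheta<\varepsilon/2C^2$. This proves \eqref{small}.

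For large $R$, a box of radius $1/R$ contains at most one rational point of height at most $(2R)^\varepsilon$. Form the measure on $k_\Sigma^N$ which puts the mass $D(\mathfrak B)$ at the distinguished rational point of each special box. By \eqref{small}, these measures converge in total variation as $R$ runs through the powers of $2$. So the pushforward of $D|_{\mathfrak C}$ to $k_\Sigma^N$ is a finite measure carried by rational points. Varying the extra place of $\Sigma$ shows that these points lie in $\mathfrak C$. Varying $\mathfrak C$ then gives
\[D=\sum_{y\in k^N\cap\Omega}c(y)\delta_y,\qquad\sum_y|c(y)|<\infty.\]
Evaluating on $y\mapsto\psi^S(x_0y)$, for $x_0\in k^N$, we obtain
\begin{equation}\label{cont}
\operatorname{vol}(\Omega)\sum_{x\in x_0+\Omega^\perp,\ x\ne0}\cU_x(\eta(x)\otimes\xi)=\sum_yc(y)\psi_S(-x_0y).
\end{equation}

\emph{An automorphic function.} For $g\in M(k_S)$, replace $\Phi_S$ by $\Phi_S(g\,\cdot\,)$ and $y_0$ by $y_0|\det g|$. Up to a power of $|\det g|$, this replaces $\eta(x)$ by $\Pi(g)^{-1}\eta(xg^{-1})$. All the constants above grow at most polynomially in $\|g\|$, and $c$ varies continuously in $\ell^1$.

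For $\gamma\in M(k)$, take $g=\gamma_S$ and $x_0=\mathbf e\gamma$. If the entries of $g$ are small, only $x=x_0$ occurs in \eqref{cont}, and this term equals
\[\Psi(\gamma)=\cU_{\mathbf e}\big(\eta(\mathbf e)\otimes\Pi(\gamma^S)\xi\big).\]
Multiplication by a rational scalar makes the entries small, and changes $\Psi$ by a value of the central character. So $\Psi$ extends to a continuous function of moderate growth on $M(k_S)$. It is not zero. Otherwise, since $\cU_{\mathbf e}$ is invariant under the rational points of the mirabolic subgroup, the Whittaker coefficient $\ell(\eta(\mathbf e))\ell(\xi)$ would vanish.

Let $K\subset M(\A^S)$ be an open compact subgroup fixing $\xi$. Then $M^+=M(k)K$ is a subgroup of finite index containing $\SL_N(\A^S)$. The function
\[(\gamma_S^{-1},m)\mapsto\cU_{\mathbf e}(\eta(\mathbf e)\otimes\Pi(\gamma^Sm)\xi)\]
extends continuously to $M(k)\backslash(M(k_S)\times M^+)$. By Frobenius reciprocity, a twist of $\Pi^S$ by a character of $M(\A^S)/M^+$ embeds in the continuous functions of moderate growth on $M(k)\backslash M(\A)$. This character is automorphic, so $\Pi^S$ itself embeds.

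Smooth at $S$, and pass to a minimal non-zero constant term. It is cuspidal, so it decreases rapidly modulo the centre of the Levi subgroup, and pairs non-trivially with some cuspidal representation. The Jacquet modules of $\Pi$ have finite length. Using two places of different residue characteristics, we see that the pairing is an exponential polynomial along the centre. Hence $\Pi^S$ embeds in a representation induced from a cuspidal one. The cuspidal factors are unitary because $\Pi$ is tempered, so this induced representation is irreducible.
\end{proof}

In the rest of the paper, a \emph{tempered} automorphic representation is an isobaric sum of cuspidal representations which are tempered at every place.

\begin{theorem}\label{tensor}
Let $F$ be a CM field. The tensor product of two tempered automorphic representations over $F$ exists. So does the induction to $F$ of a tempered automorphic representation over any CM extension $F'/F$.
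\end{theorem}

\begin{proof}
We treat in turn three tempered admissible representations $\Pi$ over $F$, defined by the local Langlands correspondence:
\[\text{(a) }\pi_1\otimes\tau'_F,\qquad\text{(b) }\pi_1\otimes\pi_2,\qquad\text{(c) }\Ind_{F'}^F\pi_1.\]
Here the $\pi_i$ are cuspidal, and $\tau'$ belongs to a family of the kind we now describe.

Let $\chi$ be a unitary Hecke character of $F$. We apply Theorem \ref{converse} over $k=F^+$ to $\Ind_F^k(\Pi\chi)$, of rank $N$. Choose $v_0$ at which all the data are unramified, with $q_{v_0}\equiv1\bmod2N$. Choose $\tau_0$ with parameter irreducible on inertia. Such a parameter is obtained by inducing a conjugate-symplectic character of conductor $2$ from a totally ramified cyclic extension of degree $2N$, and it comes from a generic supercuspidal representation \cite{JS}. Let $\tau\in\mathcal T(\tau_0,\tau_\infty)$, with $\tau_\infty$ sufficiently regular, and let $\tau_F$ be the base change of its lift.

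By Theorem \ref{regular}, $\tau'_F\otimes\tau_F$ and $\tau_{F'}$ exist and are cuspidal. Once (a) is known, $\pi_2\otimes\tau_F$ exists, and its cuspidal constituents have rank divisible by $2N$, as one sees at $v_0$. So in each case the twisted $L$-function is a product of Rankin--Selberg $L$-functions of $\pi_1\chi$ with cuspidal representations of larger rank, and Theorem \ref{converse} applies. Use two choices of $v_0$ and strong multiplicity one, and then base change to $F$. For each $\eta=\chi^c/\chi$, we obtain an isobaric sum $\Xi_\eta$ of unitary cuspidal representations which equals $\Pi\boxplus\Pi^c\eta$ at all finite places.

Define an inner product on bounded functions of the finite places by a generalized limit extending Dirichlet density. The traces of the Satake parameters of distinct unitary cuspidal representations are orthonormal. Along a sequence of distinct $\eta$, the traces of $\Xi_\eta$ therefore converge weakly to those of $\Pi$. A weak limit of isobaric sums of bounded rank is again an isobaric sum, say $\Xi$. Then $\Xi_\eta=\Xi\boxplus\Xi^c\eta$ for every $\eta$. Taking $\eta_v$ highly ramified gives $\Xi_v\cong\Pi_v$ for each finite $v$.

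It remains to compare the infinite components. In each case $\Lambda(s,\Pi\chi)$ has a functional equation, so $\Pi\chi$ and $\Xi\chi$ have the same archimedean $\gamma$-factor. The parameter of $\Xi_v$, for $v\mid\infty$, is a sum of characters $z^a\bar z^b$ with $a-b\in\Z$ and $|\Re(a+b)|<1$. So there is no cancellation in the $\gamma$-factors, and the archimedean $L$-factors agree. Take $\chi_v=(z/\bar z)^{k_v}$, with the $k_v$ large and far apart. We find that $\Xi_v$ and $\Pi_v$ have the same exponents $a$. These satisfy $2\Re a\in\Z$, which forces $b=-\bar a$. Hence $\Xi_v\cong\Pi_v$.
\end{proof}

\section{Decomposing tensor powers}\label{s5}

Let $F$ be a CM field, and let $\mathcal R$ be the free abelian group on the tempered cuspidal representations over $F$, of all ranks. By Theorem \ref{tensor} it is a ring, with non-negative structure constants. Its basis is orthonormal for the inner product of Satake traces.

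Let $T=U(1)^n$, with character group $X=\Z^n$ and Weyl group $W=S_n$. Integrals over $T$ are for the Haar probability measure. Let $R=\Z[X]^W$, and put $m_\lambda=\sum_{w\in W}e^{w\lambda}$.

\begin{proposition}\label{ST}
Let $\pi$ be a tempered cuspidal representation of $\GL_n(\A_F)$ whose exterior powers all exist. Suppose that each non-zero Laurent polynomial is non-zero at the Satake parameter $t_v$ for a set of places of density one. Then $\xi(\pi)$ exists and is cuspidal for every irreducible $\xi$.
\end{proposition}

\begin{proof}
The exterior powers define a ring homomorphism $R\to\mathcal R$. Call a product of exterior powers of $\pi$ and powers of $\omega_\pi^{-1}$ a \emph{monomial}. Let $\cA\subset\mathcal R$ be the subring spanned by the constituents of the monomials. Then $m_\lambda$ is an integral combination of monomials whose weights lie in the convex hull of $W\lambda$. Also $\|m_\lambda\|\le|W|$, so $m_\lambda$ has a bounded number of constituents.

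\emph{Step 1.} For $a\in\cA$, the integers $\langle a,m_\lambda\rangle$ are the Fourier coefficients of a measure $\mu_a$ on $T$, absolutely continuous with respect to $\mu_1$. We claim that only finitely many are non-zero, so that
\[Q_a=\sum_{\lambda\in X}\langle a,m_\lambda\rangle e^\lambda\in R.\]
Since $\mu_1$ has integral Fourier coefficients, it is a finite linear combination of characters times Haar measures of closed subgroups \cite[Chapter 3]{Rud}. So some non-zero $h\in R$ kills its singular part. If the claim fails, a sequence of distinct $m_\lambda$ has a non-zero weak limit $g$. This is an integral vector of finite norm, so $g\in\cA$. By the Riemann--Lebesgue lemma, $hg$ is orthogonal to $\cA$, and so $hg=0$. But $h(t_v)\ne0$ on a set of density one, whence $g=0$. This proves the claim.

\emph{Step 2.} The $m_\lambda$ with $|\lambda|\le L$ have $O(L^n)$ constituents in all. So $\cA$ has finite rank over $R$, and only finitely many ring homomorphisms $\cA\to\Z[X]$ extend the inclusion of $R$.

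Let $\sigma$ be a constituent of a monomial. For a set of $v$ of density one, $t_v$ separates the weights of the monomial. The Satake parameter of $\sigma_v$ then determines an element of $\Z[X]$ with non-negative coefficients, in a way compatible with products. Order the entries of $t_v$ at random, and take a limit of the joint distributions of $t_v$ and of all these elements. We obtain a finite $W$-stable set $I$ of ring homomorphisms $a\mapsto a_i$ from $\cA$ to $\Z[X]$, and non-zero functions $P_i\ge0$ on $T$, such that $P_{wi}=wP_i$ and
\begin{equation}\label{branches}
Q_a=\sum_{i\in I}P_ia_i\qquad(a\in\cA).
\end{equation}
Each $\sigma_i$ has non-negative coefficients. Choose cuspidal elements $b^1=1,\dots,b^{|I|}$ such that the matrix $(b^j_i)$ is invertible. Then \eqref{branches} shows that each $P_i$ lies in the fraction field $\Q(X)$.

Suppose that $\lambda$ occurs in $Q_{\sigma b^j}$. Then $\sigma$ occurs in $m_\lambda(b^j)^\vee$, so every $\sigma_i$ is supported within $O(1)$ of the convex hull of $W\lambda$. By \eqref{branches} and the additivity of Newton polytopes, so is every $Q_{\sigma b^{j'}}$. Hence the dominant weights of all the $Q_{\sigma b^j}$ lie within $O(1)$ of a single weight $\lambda(\sigma)$. Their coefficients are bounded. Solve \eqref{branches} for the $\sigma_i$. When $\lambda(\sigma)$ is far from the walls, we get
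\begin{equation}\label{weyl}
\sigma_i=\sum_{w\in W}w\big(f^\sigma_{w^{-1}i}\big),
\end{equation}
where $e^{-\lambda(\sigma)}f^\sigma$ lies in a fixed finite subset of $\Q(X)^I$. After clearing denominators, the terms in \eqref{weyl} have disjoint supports. So, extending $f$ linearly, we have $f^{a\sigma}_i=a_if^\sigma_i$ when $\lambda(\sigma)$ is far from the walls in terms of $a$.

Choose a sequence $\sigma_k$ such that the distance of $\lambda_k=\lambda(\sigma_k)$ from the walls tends to infinity. Let $a_0$ be the sum of all the $\wedge^j\pi$ and their duals. For fixed $r$, consider the constituents $\sigma$ of $a_0^r\sigma_k$, the matrix of $a_0$ on them, and the vectors $e^{-\lambda_k}f^\sigma$. Along a subsequence, these data are eventually constant for every $r$. In the limit we obtain a connected graph, with edge multiplicities $N_{xy}$ and non-zero vectors $f^x\in\Q(X)^I$, such that
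\begin{equation}\label{eigen}
a_0f^x=\sum_yN_{xy}f^y.
\end{equation}
Up to characters of $T$, the $f^x$ take finitely many values. Their $\Q(X)$-span is stable under $\cA$, acting diagonally.

\emph{Step 3.} Let $\nu$ be a generic regular dominant cocharacter and $t\in T$. By \eqref{weyl}, $f^x_i(t\nu(z))$ is the limit of the Laurent polynomials $(e^{-\lambda_k}\sigma_i)(t\nu(z))$ for all but finitely many $z$ with $|z|>1$. Their degrees in $z$ are bounded above, and their coefficients are dominated by those for $t=1$, which are non-negative integers. So $f^x_i(t\nu(z))$ has no poles in $1<|z|<\infty$, and $f^x_i(\nu(z))\ge0$ for $z>1$. If $f^x_i\ne0$, its leading coefficient has absolute value at least $1$. Jensen's formula then gives
\begin{equation}\label{mahler}
\int_T\log|f^x_i|\ge0.
\end{equation}

Let $\ell$ be a $\Q(X)$-linear functional which does not kill every $f^x$. Let $h_\ell(x)$ be the coefficient in $\ell(f^x)(\nu(z))$ of the lowest power of $z-1$ which occurs for any $x$. Then $h_\ell$ takes finitely many values, and $a_0(1)h_\ell(x)=\sum_yN_{xy}h_\ell(y)$. If $\ell_0$ is a coordinate, then $h_{\ell_0}\ge0$, and so $h_{\ell_0}>0$ by connectedness. By the maximum principle $h_\ell/h_{\ell_0}$ is constant, so $\ell$ kills no $f^x$. Thus the $f^x$ span a line. It is stable under $\cA$, so it is the coordinate axis of some $i\in I$.

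From now on write $f^x$ for $f^x_i$, and let $W'$ be the stabilizer of $i$. No $\sigma_{i'}$ is zero, so \eqref{weyl} shows that $I=Wi$, and that
\[\sigma_i=\sum_{w\in W'}w(e^{\lambda_k}f^x),\qquad Q_\sigma=\sum_{w\in W}w(e^{\lambda_k}P_if^x).\]
In particular $q^x=P_if^x$ lies in $\Z[X]$.

\emph{Step 4.} Since $\|\sigma\|=1$, we have $\int|\sigma_i|^2P_i=|W'|$. Let $k\to\infty$, and apply the Riemann--Lebesgue lemma on compact sets avoiding the poles. This gives $\int|f^x|^2P_i\le1$. On the other hand, by \eqref{mahler},
\[\int|f^x|^2P_i=\int|f^xq^x|\ge\exp\Big(\int\log|f^x|+\int\log|q^x|\Big)\ge1.\]
So equality holds throughout. Hence $f^x=1/\overline{q^x}$, $P_i=|q^x|^2$, and $q^x$ has Mahler measure $1$. By \cite{Boy}, $q^x$ is, up to a sign and a character, a product of cyclotomic polynomials in characters. It is therefore determined by $P_i$ up to a sign and a character. Using positivity to fix the sign, we can write $f^x=e^{\nu_x}/D$, with $D\in\Z[X]$ independent of $x$. By \eqref{eigen}, every element of $X$ is of the form $\nu_x$.

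It follows that $\sum_{w\in W'}w(h/D)\in\Q[X]$ for all $h$ in a set of generators of $\Q[X]$ over $\Q[X]^{W'}$. So $D$ divides the different of this extension. The different is $\prod(1-e^\alpha)$, over the positive roots with $s_\alpha\in W'$. Thus $P_i=\prod_{\alpha\in\Phi}(1-e^\alpha)$, for a symmetric set $\Phi$ of roots with reflections in $W'$. This set is stable under $W'$, so it is the root system of a Levi subgroup.

The inner product on $R$ is therefore that of the corresponding compact Levi subgroup of $U(n)$. The number of its blocks is $\|\pi\|^2=1$, so it is $U(n)$ itself. The character of $\xi$ thus maps to an element of $\mathcal R$ of norm $1$ and positive rank, that is, to a cuspidal representation. Its parameter at each place is $\xi\circ\operatorname{rec}(\pi_v)$, because taking local parameters is a ring homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
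After twisting, we may assume that $\pi$ is RACSDC, hence tempered, and that its central character has infinite order. The image of $r_{\pi,\iota}\times\epsilon$ is then Zariski dense in $\GL_n\times\GL_1$. By the Chebotarev density theorem, the Satake parameters satisfy the hypothesis of Proposition \ref{ST}. It remains to show that the exterior powers of $\pi$ exist. This is clear for $n\le3$. For $n=4$ it is the theorem of Kim \cite{Kim}, completed at the bad places by Henniart \cite{Hen}.

Let $n\ge5$. The compatible system $\wedge^jr_{\pi,\iota}$ is regular, totally odd, polarized, and irreducible on every open subgroup. By \cite[Theorem 5.4.1]{BLGGT}, it becomes automorphic over a Galois CM extension $F'/F$. By Brauer's theorem, $1=\sum_in_i\Ind_{F_i}^F\chi_i$, where $F'/F_i$ is soluble and $\chi_i$ is a character of $\operatorname{Gal}(F'/F_i)$. By soluble descent, the system corresponds over $F_i$, up to a power of $|\det|$, to a tempered cuspidal representation $\Pi_i$. By Theorem \ref{tensor}, we can form
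\[\Pi=\sum_in_i\Ind_{F_i}^F(\Pi_i\chi_i)\in\mathcal R.\]
This has the local parameters of $\wedge^j\pi$. No $\Pi_i$ has a non-trivial self-twist of finite order, so
\[\|\Pi\|^2=\sum_in_i\langle\Pi_i\chi_i,\Pi_i\rangle=\sum_{\chi_i=1}n_i=1.\]
Hence $\Pi$ is cuspidal, and Proposition \ref{ST} completes the proof.
\end{proof}

\begin{thebibliography}{BLGGT}
\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.
\bibitem[ADP]{ADP} S. Arias-de-Reyna, L. Dieulefait and J. P\'erez, \emph{Automorphy of $\GL_2\otimes\GL_n$ in the self-dual case}, arXiv:1611.06918.
\bibitem[Avr]{Avr} G. Avrunin, \emph{Generic cohomology for twisted groups}, Trans. Amer. Math. Soc. 268 (1981).
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
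\bibitem[Boy]{Boy} D. Boyd, \emph{Kronecker's theorem and Lehmer's problem for polynomials in several variables}, J. Number Theory 13 (1981).
\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[CKPSS]{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).
\bibitem[Clo]{Clo} L. Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, 1990.
\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).
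\bibitem[CPS]{CPS} J. Cogdell and I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES 79 (1994).
\bibitem[CPSK]{CPSK} E. Cline, B. Parshall, L. Scott and W. van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. 39 (1977).
\bibitem[EG]{EG} M. Emerton and T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, 2023.
\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'ENS 11 (1978).
\bibitem[Hel]{Hel} H. Helson, \emph{Note on harmonic functions}, Proc. Amer. Math. Soc. 4 (1953).
\bibitem[Hen]{Hen} G. Henniart, \emph{Sur la fonctorialit\'e, pour $\GL(4)$, donn\'ee par le carr\'e ext\'erieur}, Mosc. Math. J. 9 (2009).
\bibitem[Hui]{Hui} C. Y. Hui, \emph{Monodromy of Galois representations and equal-rank subalgebra equivalence}, Math. Res. Lett. 20 (2013).
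\bibitem[JS]{JS} D. Jiang and D. Soudry, \emph{The local converse theorem for $\SO(2n+1)$ and applications}, Ann. of Math. 157 (2003); \emph{Generic representations and local Langlands reciprocity law for $p$-adic $\SO_{2n+1}$}, in Contributions to automorphic forms, geometry, and number theory, 2004.
\bibitem[Kat]{Kat} N. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. 116, 1988.
\bibitem[Kim]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[KS]{KS} H. Kim and F. Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. of Math. 155 (2002).
\bibitem[KW]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture I}, Invent. Math. 178 (2009).
\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, 2011.
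\bibitem[Lar]{Lar} M. Larsen, \emph{Maximality of Galois actions for compatible systems}, Duke Math. J. 80 (1995).
\bibitem[LLLM]{LLLM} D. Le, B. Le Hung, B. Levin and S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
\bibitem[LP]{LP} M. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).
\bibitem[Maz]{Maz} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem[Mil]{Mil} D. Mili\v ci\'c, \emph{Asymptotic behavior of matrix coefficients of the discrete series}, Duke Math. J. 44 (1977).
\bibitem[NT1]{NT1} J. Newton and J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).
\bibitem[NT2]{NT2} J. Newton and J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).
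\bibitem[NT3]{NT3} J. Newton and J. Thorne, \emph{Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595.
\bibitem[NT4]{NT4} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pan]{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Ram]{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. 152 (2000).
\bibitem[Rud]{Rud} W. Rudin, \emph{Fourier analysis on groups}, Interscience, 1962.
\bibitem[Sou]{Sou} D. Soudry, \emph{Rankin--Selberg convolutions for $\SO_{2l+1}\times\GL_n$: local theory}, Mem. Amer. Math. Soc. 105 (1993); \emph{Full multiplicativity of gamma factors for $\SO_{2l+1}\times\GL_n$}, Israel J. Math. 120 (2000).
\bibitem[Tho]{Tho} J. Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, with an appendix by R. Guralnick, F. Herzig, R. Taylor and J. Thorne, J. Inst. Math. Jussieu 11 (2012).
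\end{thebibliography}
\end{document}
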